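\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\KL}{\mathrm{KL}}
\begin{document}

\title[Linear images of self-affine sponges]{The Hausdorff dimension of all linear images of self-affine sponges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
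We compute the dimension of every linear image, of any rank, of every ergodic measure of a diagonal toral endomorphism with pairwise multiplicatively independent entries, and of every Bedford--McMullen sponge with such bases. The answer comes from a linear program built from the entropies of the coordinate factors and the ranks of the sets of columns of the map. This identifies all exceptional maps in the Marstrand--Mattila theorem for these objects. In particular, a map with no vanishing maximal minor is not exceptional for any closed invariant set. In the plane this answers a question of Ferguson, Jordan and Shmerkin.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

The projection theorem of Marstrand and Mattila \cite[Chapter 9]{Mattila} states that a Borel set $\Lambda\subset\R^d$ satisfies
\[
\dim_H \pi\Lambda=\min(k,\dim_H\Lambda)\qquad\text{for almost every linear map }\pi:\R^d\to\R^k.
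\]
It says nothing about any particular $\pi$. When $\Lambda$ comes from a dynamical system one hopes for much more: a list of the exceptional maps, and the dimension of the image under each of them.

For products of Cantor sets and for self-similar sets with rotations, this program was developed by Peres and Shmerkin \cite{PS} and by Hochman and Shmerkin \cite{HS}. Ferguson, Jordan and Shmerkin \cite{FJS} took it to the non-conformal setting. They proved that a planar self-affine carpet of irrational type has no exceptional direction besides the two axes, and asked whether this persists for all closed sets invariant under $(x,y)\mapsto(mx,ny)$ on the torus. Versions for Bernoulli, Gibbs and self-affine measures in the plane were proved in \cite{FFS,Almarza,Pyorala}; see \cite{Falconer} for a survey.

Less is known in higher dimensions. Algom and Shmerkin \cite{AS} gave a criterion for self-similar measures. B\'ar\'any, K\"aenm\"aki and Kolossv\'ary \cite{BKK} treated projections of strongly irreducible self-affine measures onto lines, and \cite{FX,MS} concern self-affine sets with typical translations. The result closest to ours is that of Corso and Shmerkin \cite{CS}, who treat products of Cantor sets in independent bases and maps $\pi$ in general position with respect to the axes.

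Here we solve the problem for \textbf{self-affine sponges}, the higher-dimensional analogues of Bedford--McMullen carpets, and for all ergodic measures on them. We assume no product structure, no mixing, and nothing about $\pi$.

Let us describe the setting. Fix real numbers $m_1,\dots,m_d>1$ and non-empty sets $\cA_i\subset[0,m_i-1]$ whose distinct elements are at least $1$ apart. Put $\cA=\cA_1\times\dots\times\cA_d$ and $\chi_i=\log m_i$; all logarithms are to base $2$. A sequence $\omega\in\cA^\N$ codes the point $x(\omega)$ with coordinates
\[
x_i(\omega)=\sum_{n\ge1}\omega_{i,n}m_i^{-n}.
\]
The system is of \textbf{irrational type} if $\chi_i/\chi_j\notin\Q$ whenever $i\ne j$. The \textbf{sponge} with digit set $\cD\subset\cA$ is $x(\cD^\N)$. The main case is that of integers $m_i$ and $\cA_i=\{0,\dots,m_i-1\}$. There the shift codes the toral endomorphism $T=\mathrm{diag}(m_1,\dots,m_d)$, and every ergodic measure of $T$ is the image of an ergodic measure of the shift.

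Let $\rho$ be an ergodic shift-invariant measure on $\cA^\N$, and let $\pi:\R^d\to\R^k$ be linear. For $I\subset[d]=\{1,\dots,d\}$, let $h(I)$ be the entropy of the process $(\omega_{i,n})_{i\in I}$ under $\rho$. Let $r(I)=\dim\pi\R^I$, where $\R^I$ is the span of the basis vectors $e_i$, $i\in I$. Define
\begin{equation}\label{LP}
D(\pi,\rho)=\max\Big\{\sum_{i=1}^d z_i\ :\ z_i\ge0,\ \ \sum_{i\in I}\chi_iz_i\le h(I)\ \text{ and }\ \sum_{i\in I}z_i\le r(I)\ \text{ for all }I\subset[d]\Big\}.
\end{equation}
One may think of $z_i$ as the amount of dimension carried by the $i$-th coordinate. Our main results are the following.

\begin{thm}\label{main}
Suppose that the system is of irrational type. Let $\rho$ be an ergodic shift-invariant measure on $\cA^\N$ and let $\mu$ be its image in $\R^d$. Then for every linear map $\pi:\R^d\to\R^k$ the measure $\pi\mu$ is exact dimensional, and
\[
\dim\pi\mu=D(\pi,\rho).
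\]
\end{thm}

\begin{thm}\label{sets}
Let $\Lambda$ be a sponge of irrational type with digit set $\cD$. Then for every linear map $\pi:\R^d\to\R^k$,
\[
\dim_H\pi\Lambda=\max_p D(\pi,p^\N),
\]
where $p$ ranges over the probability vectors on $\cD$.
\end{thm}

For $\pi$ the identity these are the formulas of Kenyon and Peres \cite{KP}. In general the dimension depends on $\pi$ only through the list of linearly independent sets of its columns, so it takes finitely many values. Call $\pi:\R^d\to\R^k$, $k\le d$, \textbf{non-principal} if none of its $k\times k$ minors vanishes. Identifying the torus with $[0,1)^d$, we obtain:

\begin{cor}\label{nonprincipal}
Let $m_1,\dots,m_d\ge2$ be pairwise multiplicatively independent integers and let $\pi$ be non-principal. Then
\[
\dim\pi\mu=\min(k,\dim\mu)\qquad\text{and}\qquad\dim_H\pi\Lambda=\min(k,\dim_H\Lambda)
\]
for every ergodic measure $\mu$ of $T$ and every non-empty closed $T$-invariant set $\Lambda$.
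\end{cor}

The case $d=2$ answers the question of \cite{FJS}. The irrationality assumption cannot be dropped, as the map $x_1+x_2$ shows when $m_1=m_2=5$ and $\cD=\{0,1\}^2$.

In the plane, a dimension drop is always explained by a coordinate projection. One might therefore expect that $\dim_H\pi\Lambda$ is the least of the obvious upper bounds $r(I)+\dim_H\Lambda_{I^c}$, where $\Lambda_{I^c}$ is the projection to the coordinates outside $I$. This already fails for $d=3$. Take
\[
(m_1,m_2,m_3)=(3,2,5),\qquad \cD=\{(a,b,b):a\in\{0,2\},\ b\in\{0,1\}\},\qquad \pi x=(x_1+x_2,x_3).
\]
The uniform vector $p$ maximizes every $h(I)$. The constraints in \eqref{LP} reduce to $z_1\log3\le1$, $z_2+z_3\log5\le1$ and $z_1+z_2\le1$. Hence
\[
\dim_H\pi\Lambda=1+\frac1{\log3\,\log5}\approx1.27,
\]
whereas the least obvious bound is $1+1/\log5\approx1.43$.

The dual form of \eqref{LP} explains this. Both $h$ and $r$ are increasing submodular set functions vanishing at $\emptyset$. For such a function $f$ and for $\theta\in[0,\infty)^d$, write $v(I)=\sum_{i\in I}v_i$ and
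\[
\cP(f)=\{v\in[0,\infty)^d:v(I)\le f(I)\text{ for all }I\},\qquad \hat f(\theta)=\int_0^\infty f(\{i:\theta_i>\sigma\})\,d\sigma .
\]
Edmonds \cite{Edmonds} proved that $\hat f(\theta)=\max\{\theta\cdot v:v\in\cP(f)\}$. Since $\theta\cdot v=\int_0^\infty v(\{i:\theta_i>\sigma\})\,d\sigma$, any $v$ attaining this maximum satisfies
\begin{equation}\label{tight}
v(\{i:\theta_i>\sigma\})=f(\{i:\theta_i>\sigma\})\qquad\text{for all }\sigma\ge0 .
\end{equation}
Writing $t/\chi=(t_i/\chi_i)_i$, we will see that
\begin{equation}\label{dual}
D(\pi,\rho)=\min_{t\in[0,1]^d}\Delta(t),\qquad\text{where}\quad \Delta(t)=\hat h(t/\chi)+\hat r(\one-t).
\end{equation}
The number $\Delta(t)$ is the upper bound obtained by covering $\mu$ with boxes of sides $\delta^{t_1},\dots,\delta^{t_d}$, and the image of each box with $\delta$-balls. The obvious bounds come from the vertices of $[0,1]^d$, but the minimum can be attained elsewhere. Theorem \ref{main} says that no covering does better than one by boxes parallel to the axes. Its core is the following lower bound.

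\begin{prop}\label{keyprop}
In the setting of Theorem \ref{main}, let $t\in(0,1]^d$, and let $v\in\cP(h)$ and $w\in\cP(r)$ attain the maxima $\hat h(t/\chi)$ and $\hat r(\one-t)$. Then the lower local dimension of $\pi\mu$ is almost everywhere at least $\sum_i\min(v_i/\chi_i,w_i)$.
\end{prop}

Magnifying $\mu$ along cubes cannot give this bound; in the example it gives only $1$. We magnify along boxes of shape $t$ instead. The difficulty is that two kinds of ties then occur together. Coordinates with equal $t_i$ are mixed by $\pi$, while coordinates with equal $t_i/\chi_i$ are correlated by $\rho$. We deal with one value of $t_i$ at a time, conditioning on the others, and show that certain extremal subspaces must be coordinate subspaces.

Several ingredients have predecessors. Building a stationary process from a large slice is Furstenberg's idea \cite{F70,F08}, and the semicontinuity of projected entropy is from \cite{HS}. Wu \cite{Wu25} showed, in the plane, that Hochman's inverse theorem \cite{Hochman} forces entropy to increase when an exceptional direction is perturbed. Proposition \ref{perturb} extends his argument to subspaces and to random perturbations. The zero entropy of the rotation which drives the slopes is exploited in the proofs of the slicing conjecture by Wu \cite{Wu19} and Austin \cite{Austin}.

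We do not know whether Theorem \ref{main} extends to sponges whose contraction ratios depend on the digit. Nor do we have a formula for $\dim_H\pi\Lambda$ when $\Lambda$ is a general closed invariant set and $\pi$ has vanishing minors.

Section \ref{sec:inverse} contains an inverse theorem for weakly dependent sums, which is applied to perturbations of subspaces in Section \ref{sec:rigid}. Section \ref{sec:local} proves a local projection theorem. Proposition \ref{keyprop} is proved in Section \ref{sec:key}, and the main results in Section \ref{sec:main}. Throughout, $P_W$ is the orthogonal projection with \emph{kernel} $W$.

\section{A discrete inverse theorem}\label{sec:inverse}

When the kernel of a projection is tilted slightly, the fine digits of one variable are added to the coarse digits of another. These two are only approximately independent, so we need a form of Hochman's inverse theorem which tolerates some dependence.

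For a random vector $Y$ and $s\ge0$, let $[Y]_s$ be the dyadic cube of side $2^{-\lfloor s\rfloor}$ containing $Y$. Write $H_s(Y|\cG)=H([Y]_s|\cG)$, and define $H_s(\alpha)$ likewise for a measure $\alpha$. Braces denote the coordinatewise fractional part. If $Y$ has law $\alpha$, the conditional law of $\{2^iY\}$ given $[Y]_i$ is a \textbf{level-$i$ component} of $\alpha$.

We use freely the chain rule, concavity, and the fact that a variable with $O(1)$ possible values has entropy $O(1)$. We write $I(\cdot\,;\cdot|\cdot)$ for mutual information and $\KL$ for relative entropy. By Pinsker's inequality and the uniform continuity of entropy, if $\alpha,\alpha'$ are probability measures on a set of $N$ points and $F$ is any map, then
\begin{equation}\label{pinsker}
|H(F\alpha)-H(F\alpha')|\le1+C_N\,\KL(\alpha\|\alpha').
\end{equation}

\begin{thm}[{Hochman \cite[Theorem 2.8]{Hochman}}]\label{hochman}
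For $\eps>0$ and all large integers $l$ there is $\delta>0$ such that the following holds for all large integers $M$. If $\alpha,\beta$ are probability measures on $[0,1)^k$ with $H_M(\alpha*\beta)<H_M(\alpha)+\delta M$, then there are subspaces $V_0,\dots,V_M$ with this property. Choose $i\in\{0,\dots,M\}$ uniformly, and then random level-$i$ components $\alpha',\beta'$ of $\alpha,\beta$. With probability greater than $1-\eps$,
\[
H_l(\alpha')\ge H_l(P_{V_i}\alpha')+l(\dim V_i-\eps),
\]
and $\beta'$ gives mass at least $1-\eps$ to the $\eps$-neighbourhood of a translate of $V_i$.
\end{thm}

Say that a measure $\lambda$ on $[0,1)^k$ is \textbf{$(\eps,l)$-saturated} if
\begin{equation}\label{saturated}
H_l(\lambda)\ge H_l(P_V\lambda)+l(\dim V-2\eps)
\end{equation}
for some non-zero rational subspace $V$. Rationality is imposed only so that $V$ can be chosen measurably.

\begin{thm}\label{inverse}
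Let $0<\eps<1/4$, let $l$ be large in terms of $\eps$, and let $M$ be large in terms of $\eps$ and $l$. Suppose that for each $n$ in an infinite set of integers we are given random vectors $Y,Z$ in $\R^k$, bounded uniformly in $n$, and a $\sigma$-algebra $\cG$, such that
\[
I([Y]_n;[Z]_n\,|\,\cG)=o(n)\qquad\text{and}\qquad H_n(Y+Z|\cG)\le H_n(Y|\cG)+o(n).
\]
Put $\cG_{j,i}=\cG\vee\sigma([Y]_{j+i},[Z]_j)$. Choose $j\in\{0,\dots,n-M-l\}$ and $i\in\{0,\dots,M\}$ uniformly, and let $p_n$ be the probability that the conditional law of $\{2^{j+i}Y\}$ given $\cG_{j,i}$ is $(\eps,l)$-saturated. Then
\[
\tfrac1nH_n(Z|\cG)\le k\,p_n+O(1/\log(1/\eps))+o(1),
\]
where the implied constant depends only on $k$.
\end{thm}

\begin{proof}
All $O(\cdot)$ constants in this proof depend only on $k$. Suppose first that $\alpha,\beta$ satisfy the hypothesis of Theorem \ref{hochman}. Let $p(\alpha)$ be the probability that $\alpha'$ is $(\eps,l)$-saturated. Moving $V_i$ by less than $2^{-l}$ changes $H_l(P_{V_i}\alpha')$ by $O(1)$, so the proportion of $i$ with $V_i\ne0$ is at most $p(\alpha)+\eps$. Let $b=\lfloor\log(1/\eps)\rfloor$. If $V_i=0$ and the conclusion of Theorem \ref{hochman} holds for $\beta'$, then $H_b(\beta')=O(1)$. Therefore
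\[
\frac b{M+1}\big(H_M(\beta)-kb\big)\le\E H_b(\beta')\le kb\,(p(\alpha)+2\eps)+O(1),
\]
and for large $M$ we get
\begin{equation}\label{consequence}
\tfrac1MH_M(\beta)\le k\,p(\alpha)+O(1/\log(1/\eps)).
\end{equation}

Now let $\gamma_j$ be the conditional law of $(\{2^jY\},\{2^jZ\})$ given $\cG_{j,0}$, and let $\alpha_j,\beta_j$ be its marginals. Below, $\E$ includes the average over $j$. By the chain rule,
\[
I([Y]_{j+M};[Z]_{j+M}|\cG_{j,0})\le I([Y]_{j+M};[Z]_{j+M}|\cG)-I([Y]_j;[Z]_j|\cG).
\]
The right side telescopes, so its average over $j$ is $o(1)$. Applying \eqref{pinsker} to the level-$M$ discretizations of $\gamma_j$ and $\alpha_j\times\beta_j$, we obtain
\[
\E H_M(\alpha_j*\beta_j)\le\E H_{j+M}(Y+Z|\cG_{j,0})+O(1)+o(1)\le\tfrac MnH_n(Y+Z|\cG)+O(1)+o(1).
\]
The last step holds because $\cG_{j,0}$ leaves $O(1)$ possibilities for $[Y+Z]_j$. In the other direction, conditioning on $[Z]_n$ in place of $[Z]_j$ and telescoping gives
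\[
\E H_M(\alpha_j)\ge\tfrac MnH_n(Y|\cG,[Z]_n)-o(1)=\tfrac MnH_n(Y|\cG)-o(1).
\]
In the same way, $\E H_M(\beta_j)\ge\frac MnH_n(Z|\cG)-o(1)$.

Thus $H_M(\alpha_j*\beta_j)-H_M(\alpha_j)$ has mean at most $O(1)+o(1)$, and it is always at least $-O(1)$. By Markov's inequality it is less than $\delta M$ outside an event of probability $O(1/(\delta M))+o(1)$, which is at most $\eps$ for large $M$ and $n$. Off this event \eqref{consequence} applies to $\alpha_j,\beta_j$. Since $\E\,p(\alpha_j)=p_n$, taking expectations completes the proof.
\end{proof}

\section{Rigid subspaces}\label{sec:rigid}

In this section we single out the subspaces that account for all dimension drops of a stationary magnification process. We then show that they cannot be moved without increasing entropy.

A \textbf{scaling flow} on a Euclidean space $E$ consists of an ergodic measure-preserving flow $(\phi_s)_{s\in\R}$ on a standard probability space, a bounded random vector $X$ in $E$, and a $\sigma$-algebra $\cF_0$, such that $\cF_s=\phi_s^{-1}\cF_0$ increases with $s$ and
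\[
X_s:=X-2^{-s}X\circ\phi_s\quad\text{is $\cF_s$-measurable for all }s\ge0 .
\]
So $\cF_s$ locates $X$ to within $O(2^{-s})$. This is a variant of Furstenberg's CP processes \cite{F08}.

Let $\nu$ be the conditional law of $X$ given $\cF_0$, and put $f_s(W)=H_s(P_W\nu)$ for a subspace $W\subset E$. Then $\nu\circ\phi_s$ is the conditional law of $2^s(X-X_s)$ given $\cF_s$. The chain rule and concavity show that, almost surely for all $W$,
\begin{equation}\label{superadd}
f_{s+s'}(W)\ge f_s(W)+\E[f_{s'}(W)\circ\phi_s\,|\,\cF_0]-O(1).
\end{equation}
Also,
\begin{equation}\label{cont}
|f_s(W)-f_s(W')|=O(1)\qquad\text{if }\|P_W-P_{W'}\|\le2^{-s}.
\end{equation}
By \eqref{superadd} the limit
\[
e(W)=\lim_{s\to\infty}\tfrac1s\E f_s(W)=\lim_{s\to\infty}\tfrac1sH_s(P_WX|\cF_0)
\]
exists, and $e(W)\ge(\E f_s(W)-O(1))/s$ for every $s>0$. With \eqref{cont}, this shows that $e$ is lower semicontinuous. Clearly
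\begin{equation}\label{lip}
e(W)\le e(U)\le e(W)+\dim W-\dim U\qquad\text{if }U\subset W .
\end{equation}

We call $W$ \textbf{rigid} if $e(U)>e(W)$ for all $U\subsetneq W$, and $e(V)>e(W)+\dim W-\dim V$ for all $V\supsetneq W$. By compactness and semicontinuity there is then $c>0$ such that, for all such $U$ and $V$,
\begin{equation}\label{gap}
e(U)\ge e(W)+c,\qquad e(V)\ge e(W)+\dim W-\dim V+c .
\end{equation}

\begin{lemma}\label{exists}
For every subspace $K$ there is a rigid subspace $S$ with $e(K)\ge e(S)+\dim P_KS$.
\end{lemma}

\begin{proof}
Choose $U\subset K$ of least dimension with $e(U)=e(K)$. Then choose $S\supset U$ of greatest dimension with $e(S)+\dim S=e(U)+\dim U$. We have $e(K)=e(S)+\dim S-\dim U\ge e(S)+\dim P_KS$.

The second condition for rigidity follows from \eqref{lip} and the maximality of $S$. If the first fails, then $e(S')=e(S)$ for some hyperplane $S'$ of $S$. Put $U'=U\cap S'$. By \eqref{lip},
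\[
e(U')\le e(S')+\dim S'-\dim U'=e(U)+\dim U-\dim U'-1 .
\]
This is absurd if $U'=U$. Otherwise it gives $e(U')=e(U)$, contradicting the minimality of $U$.
\end{proof}

The next lemma says that lower bounds for projected entropy survive conditioning on a small amount of extra information, even when the subspace depends on that information. Let $\Xi$ be a random variable with finitely many values, possibly defined on an extension of the probability space, and write
\[
J_\Xi(s,s')=H(\Xi|\cF_s)-H(\Xi|\cF_{s'}).
\]

\begin{lemma}\label{robust}
Let $\cK$ be a compact set of subspaces and let $\psi\le e$ be a continuous function on $\cK$. For each $\eps>0$ there is $C_\eps$ such that, for all $s,l\ge0$, all $\Xi$, and all $\cF_s\vee\sigma(\Xi)$-measurable random subspaces $U\in\cK$,
\[
H_{s+l}(P_UX|\cF_s,\Xi)\ge l\,(\E\psi(U)-\eps)-C_\eps\big(1+J_\Xi(s,s+l)\big).
\]
\end{lemma}

\begin{proof}
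We first claim that for all large $b$, outside an event of probability $\eps$,
\begin{equation}\label{uniform}
f_b(U)\ge b\,(\psi(U)-\eps)\qquad\text{for all }U\in\cK .
\end{equation}
Fix $U_0\in\cK$. An ergodic flow has only countably many eigenvalues, so we can take an arbitrarily large $a$ for which $\phi_a$ is ergodic. If $\|P_U-P_{U_0}\|\le2^{-a}$, then \eqref{superadd} and \eqref{cont} give
\[
f_b(U)\ge\sum_{0\le j<\lfloor b/a\rfloor}\big(\E[f_a(U_0)\circ\phi_{ja}|\cF_0]-O(1)\big).
\]
The right side does not depend on $U$. Divided by $b$, it converges almost surely to $(\E f_a(U_0)-O(1))/a$, which exceeds $\psi(U_0)-\eps/2$ when $a$ is large. The claim follows from the continuity of $\psi$ and the compactness of $\cK$.

Fix such a $b>1/\eps$. For $s'\ge s$ let $\zeta=[2^{s'}(X_{s'+b}-X_{s'})]_b$. This variable takes $O_b(1)$ values, and it locates $X\circ\phi_{s'}$ to within $O(2^{-b})$. It is $\cF_{s'+b}$-measurable, so $I(\zeta;\Xi|\cF_{s'})\le J_\Xi(s',s'+b)$. Apply \eqref{pinsker} to the conditional laws of $\zeta$ given $\cF_{s'}\vee\sigma(\Xi)$ and given $\cF_{s'}$. Together with \eqref{uniform}, this yields
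\[
H_{s'+b}(P_UX|\cF_{s'},\Xi)\ge b\,(\E\psi(U)-O(\eps))-C_bJ_\Xi(s',s'+b).
\]
Finally, by the chain rule,
\[
H_{s+l}(P_UX|\cF_s,\Xi)\ge\sum_{0\le j<\lfloor l/b\rfloor}\big(H_{s+(j+1)b}(P_UX|\cF_{s+jb},\Xi)-O(1)\big).
\]
The terms $J_\Xi$ telescope, and we obtain the lemma with $O(\eps)$ in place of $\eps$.
\end{proof}

\begin{prop}\label{perturb}
Let $W\ne0,E$ be rigid, fix an integer $q\ge1$, and write $N=(q+1)n$. Suppose that for each large $n$ we are given a variable $\Xi$ as above and an $\cF_0\vee\sigma(\Xi)$-measurable random subspace $W'$, such that
\begin{enumerate}[(i)]
\item $J_\Xi(0,N)=o(n)$;
\item $\|P_W-P_{W'}\|=O(2^{-qn})$, and $\frac1n\log\|P_W-P_{W'}\|\to-q$ in probability.
\end{enumerate}
Then $\liminf_{n\to\infty}\frac1NH_N(P_{W'}X|\cF_0,\Xi)>e(W)$.
\end{prop}

\begin{proof}
Write $e=e(W)$ and $\cG_0=\cF_0\vee\sigma(\Xi)$. Suppose that $H_N(P_{W'}X|\cG_0)\le Ne+o(n)$ along a subsequence, and restrict $n$ to it. Let $y=P_WX$. Lemma \ref{robust} and the definition of $e$ give, uniformly for $0\le s\le s'\le N$,
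\begin{equation}\label{yent}
H_{s'}(y|\cF_s,\Xi)\ge(s'-s)e-o(n),\qquad H_s(y|\cG_0)=se+o(n).
\end{equation}
By (ii), $W'$ is the graph of $-2^{-qn}L$ for a $\cG_0$-measurable linear map $L:W\to W^\perp$, where $\|L\|=O(1)$ and $\frac1n\log\|L\|\to0$ in probability. Identify $W^\perp$ with $\R^k$ and put
\[
Y=\{2^{qn}y\},\qquad Z=L(X-y),\qquad\cG=\cG_0\vee\sigma([y]_{qn}).
\]
We check the hypotheses of Theorem \ref{inverse}.

The vector $y+2^{-qn}Z$ is a uniformly bi-Lipschitz image of $P_{W'}X$, and it locates $y$ to within $O(2^{-qn})$. Hence, by \eqref{yent},
\[
H_n(Y+Z|\cG)=H_N(P_{W'}X|\cG_0)-H_{qn}(y|\cG_0)+O(1)\le ne+o(n).
\]
Also $H_n(Y|\cG)=ne+o(n)$. Since $\cF_{qn}$ and $\Xi$ leave $O(1)$ possibilities for $([y]_{qn},[Z]_n)$,
\[
H_n(Y|\cG,[Z]_n)\ge H_N(y|\cF_{qn},\Xi)-O(1)\ge ne-o(n).
\]
So both hypotheses hold.

Next we show that $Z$ has positive entropy. Let $U$ be the orthogonal complement in $W$ of a top singular vector of $L$. Given $\cG_0$, the pair $([y]_n,[Z]_n)$ leaves $O(1+\|L\|^{-1})$ possibilities for $[P_UX]_n$. Apply Lemma \ref{robust} to the set of hyperplanes of $W$ with $\psi=e+c$, as \eqref{gap} allows. This gives $H([y]_n,[Z]_n|\cG_0)\ge n(e+c)-o(n)$. By \eqref{yent},
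\[
H([y]_{qn},[Z]_n|\cG_0)\ge H([y]_n,[Z]_n|\cG_0)+H_{qn}(y|\cF_n,\Xi)-O(1)\ge qne+cn-o(n).
\]
Therefore
\begin{equation}\label{Zent}
H_n(Z|\cG)\ge cn-o(n).
\end{equation}

It remains to bound the probability $p_n$ of Theorem \ref{inverse}. Fix $j,i$. Let $V\subset W^\perp$ be a measurably chosen subspace satisfying \eqref{saturated} if the conditional law of $\{2^{j+i}Y\}$ given $\cG_{j,i}$ is saturated, and let $V=0$ otherwise. With $s=qn+j+i$ we then have
\[
H_{j+i+l}(Y|\cG_{j,i})\ge H_{s+l}(P_{W+V}X|\cG_{j,i})+l(\E\dim V-2\eps)-O(1).
\]
Put $\Xi'=(\Xi,[y]_s,[Z]_j)$. Then $\cG_{j,i}\subset\cF_s\vee\sigma(\Xi')$. Moreover $H(\Xi'|\cF_s,\Xi)=O(1)$, so $J_{\Xi'}(s,s+l)\le J_\Xi(s,s+l)+O(1)$. Apply Lemma \ref{robust} to $\Xi'$ and the set of subspaces containing $W$, with $\psi(W)=e$ and $\psi(W+V)=e+c-\dim V$ for $V\ne0$. We get
\[
H_{j+i+l}(Y|\cG_{j,i})\ge l\big(e+c\,\mathbb P(V\ne0)-3\eps\big)-O_\eps\big(1+J_\Xi(s,s+l)\big).
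\]
Now average over $j$ and $i$. The left side is at most $H_{j+i+l}(Y|\cG)-H_{j+i}(Y|\cG)$, whose average is at most $le+o(1)$. By (i), the average of $J_\Xi(s,s+l)$ is $o(1)$. If $l$ is large in terms of $\eps$, we conclude that $cp_n\le4\eps+o(1)$.

Theorem \ref{inverse} and \eqref{Zent} now give $c\le4k\eps/c+O(1/\log(1/\eps))$, which is false for small $\eps$.
\end{proof}

\section{A local projection theorem}\label{sec:local}

We now build a space on which magnification along boxes of shape $t$ is a flow, and prove a projection theorem for all of its ergodic measures. The system is assumed to be of irrational type.

Fix $t\in(0,\infty)^d$ and let $\theta=t/\chi$. The distinct values $\tau$ of the $t_i$ are called \textbf{levels}, and $E_\tau$ is the span of the $e_i$ with $t_i=\tau$. A subspace $W$ is \textbf{graded} if $W=\bigoplus_\tau W_\tau$ with $W_\tau\subset E_\tau$. For a vector $Y\in\R^d$, let $\langle Y\rangle_s$ be the dyadic box with sides $2^{-\lfloor st_i\rfloor}$ containing $Y$.

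We also partition $[d]$ into \textbf{classes} according to the value of $\theta_i$. For a class $C$, let $\theta_C$ be this value and let $C^+=\{j:\theta_j>\theta_C\}$. Let $\Omega_C$ be the suspension, with roof $1$, of the two-sided shift on the alphabet $\prod_{j\in C\cup C^+}\cA_j$, run at speed $\theta_C$. Let $(\phi_s)$ be the product flow on the compact space $\Omega=\prod_C\Omega_C$.

A point of $\Omega_C$ consists of a phase $u_C\in[0,1)$ and a sequence of symbols. The entries of the symbols indexed by $i\in C$ are the \textbf{digits} $a_{i,n}$, and those indexed by $C^+$ are the \textbf{labels}. Labels will record digits of other coordinates which are known in advance. Write $u=(u_C)_C$, let $u_i=u_C$ for $i\in C$, and put
\[
x_i=\sum_{n\ge1}a_{i,n}m_i^{-n},\qquad g(u)=\mathrm{diag}(m_i^{u_i}),\qquad X=g(u)x .
\]
Let $\cF_0$ be generated by $u$, all labels, and the digits with $n\le0$. Then $\cF_s=\phi_s^{-1}\cF_0$ is generated by $u$, all labels, and the digits with $n\le u_i+s\theta_i$. For $s\ge0$,
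\begin{equation}\label{scaling}
X\circ\phi_s=\mathrm{diag}(2^{st_i})(X-X_s),
\end{equation}
where the $\cF_s$-measurable vector $X_s$ is obtained from $X$ by discarding the remaining digits.

Let $A_s$ be the list of digits, and $B_s$ the list of labels, in positions $1\le n\le s\theta_C+1$ of each class $C$. Given $u$, the variables $A_s$ and $\langle X\rangle_s$ determine each other up to $O(1)$ choices, and the same holds in each coordinate separately.

\begin{lemma}\label{zero}
Let $\mathbf P$ be an invariant probability measure on $\Omega$, and let $\cI$ be the $\sigma$-algebra of invariant sets. As $s\to\infty$:
\begin{enumerate}[(a)]
\item $I(u;A_s,B_s)=o(s)$;
\item $H(\xi|\xi',B_s,\tilde u)\le H(\xi|\xi',\cF_0\vee\cI)+o(s)$, uniformly over finite-valued functions $\tilde u$ of $u$ and functions $\xi,\xi'$ of $(A_s,\tilde u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $s$ is an integer. Let $\alpha$ and $\beta$ be the finite partitions recording, for each class, the possibly empty word of digits, respectively labels, in positions $1\le n\le u_C+\theta_C$. Write $\alpha^s=\bigvee_{0\le j<s}\phi_j^{-1}\alpha$, and similarly $\beta^s$. The list of all $\lfloor u_C+j\theta_C\rfloor$ with $j\le s$ takes $O(s^d)$ values. So replacing $A_s,B_s$ by $\alpha^s,\beta^s$ changes entropies by $O(\log s)$.

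The factor $\mathcal Z=\sigma(u)\vee\cI$ has zero entropy for $\phi_1$, so conditioning on it does not change the entropy rate of a finite partition. This gives (a). Next, $\cF_0\vee\cI$ is generated by $\mathcal Z$, the whole $\beta$-process, and the past of the $\alpha$-process. By the relative Pinsker formula (see \cite{Downarowicz}),
\[
H(\alpha^s|\cF_0\vee\cI)=s\big(h(\phi_1,\alpha\vee\beta|\mathcal Z)-h(\phi_1,\beta|\mathcal Z)\big)=H(\alpha^s|\beta^s)+o(s).
\]
Finally, the difference of the two entropies in (b) is
\[
I(\xi;\cF_0\vee\cI|\xi',B_s,\tilde u)\le I(A_s;\cF_0\vee\cI|B_s,\tilde u)\le H(A_s|B_s)-H(A_s|\cF_0\vee\cI)=o(s).\qedhere
\]
\end{proof}

For a graded subspace $W$, the entropy along its translates is measured by
\[
F_s(W)=H(A_s\,|\,\cF_0,\langle P_WX\rangle_s).
\]

\begin{prop}\label{local}
Let $\mathbf P$ be an ergodic measure on $\Omega$ and let $K$ be graded. Then there is $I\subset[d]$ such that
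\[
F_s(K)\le F_s(\R^I)-s\sum_\tau\tau\dim P_K(\R^I\cap E_\tau)+o(s).
\]
\end{prop}

\begin{proof}
We replace the spaces $K_\tau$ by coordinate subspaces one at a time, starting with the largest level. It is therefore enough to prove the following. Let $W$ be graded, and let $\tau$ be a level such that $W_{\tau'}$ is a coordinate subspace for all $\tau'>\tau$. For $U\subset E_\tau$, let $W[U]$ be obtained from $W$ by replacing $W_\tau$ with $U$. Then there is a coordinate subspace $S\subset E_\tau$ with
\begin{equation}\label{onelevel}
F_s(W)\le F_s(W[S])-s\tau\dim P_WS+o(s).
\end{equation}
Dividing $t$ by $\tau$ only changes the unit of time, so we assume that $\tau=1$.

\emph{Step 1: conditioning on the other levels.} Let $X'$ be the component of $X$ in $E_1$, and let $Y$ be the component of $P_WX$ orthogonal to $E_1$. Put $\cF'_0=\cF_0\vee\sigma(Y)$. Since $W$ is graded, \eqref{scaling} shows that $\phi_s^{-1}\cF'_0=\cF_s\vee\sigma(Y)$ for $s\ge0$. Thus $X'$ and $\cF'_0$ define a scaling flow on $E_1$. Let $e$ be its entropy function.

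Let $b(s)=H(\langle Y\rangle_s|\cF_0)$. For $s'\ge s$, stationarity and \eqref{scaling} give
\[
0\le I(A_s;\langle Y\rangle_{s'}\,|\,\cF_0,\langle Y\rangle_s)=b(s')-b(s)-b(s'-s)+O(1).
\]
In particular $b(s)/s$ converges to a limit $\bar b$. Average the identity over $s'=s,2s,\dots,js$ and let $j\to\infty$. By martingale convergence,
\[
I(A_s;Y\,|\,\cF_0,\langle Y\rangle_s)=s\bar b-b(s)+O(1)=o(s).
\]
Since $A_s$ and $u$ leave $O(1)$ possibilities for $[P_UX']_s$, it follows that for every $U\subset E_1$,
\begin{equation}\label{conserve}
H_s(P_UX'\,|\,\cF_0,\langle Y\rangle_s)=s\,e(U)+o(s).
\end{equation}
Hence $F_s(W[U])=H(A_s|\cF_0,\langle Y\rangle_s)-s\,e(U)+o(s)$. By Lemma \ref{exists}, \eqref{onelevel} will follow once we show that every rigid subspace of this scaling flow is a coordinate subspace. Suppose that $U$ is rigid and is not a coordinate subspace.

\emph{Step 2: resampling the phases.} Choose an integer $q\ge1$ with $\tau'(q+1)\le q$ for all levels $\tau'<1$. For large $n$ put $N=(q+1)n$, $A=A_N$ and $B=B_N$. Let $\hat u$ and $\tilde u$ be $u$ rounded down to multiples of $2^{-qn}$ and $2^{-N}$ respectively. Sample $u'$ from the conditional law of $u$ given $(A,B,\hat u)$, conditionally independently of everything else. Let $\Xi$ be $u'$ rounded down to multiples of $2^{-N}$, and put
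\[
U'=g(u-\Xi)U .
\]
We will apply Proposition \ref{perturb} to $U$ and $U'$. By conditional independence and Lemma \ref{zero}(a),
\[
J_\Xi(0,N)\le H(\Xi|\hat u)-H(\Xi|A,B,\hat u)\le I(u;A,B|\hat u)\le I(u;A,B)=o(n).
\]
This is hypothesis (i). Also $\|P_U-P_{U'}\|=O(2^{-qn})$, since $u$ and $u'$ have the same rounding $\hat u$.

\emph{Step 3: the perturbation is not too small.} By ergodicity, the law of $u$ is Haar measure on a coset of the subtorus $\mathbb H$ in which the line $\R(\theta_C)_C$ is dense. Let $\mathfrak h$ be the tangent space of $\mathbb H$, and let $\ell$ be its dimension.

If $i\ne j$ and $t_i=t_j=1$, then $\theta_i/\theta_j=\chi_j/\chi_i$ is irrational, so $\mathbb H$ projects onto the $2$-torus of $(u_i,u_j)$. Hence there is $\zeta\in\mathfrak h$ for which the numbers $\chi_i\zeta_i$ with $t_i=1$ are distinct. The only subspaces of $E_1$ invariant under $\mathrm{diag}(\chi_i\zeta_i)$ are the coordinate subspaces. So
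\[
\mathfrak h_0=\{\zeta\in\mathfrak h:\mathrm{diag}(\chi_i\zeta_i)U\subset U\}
\]
is a proper subspace of $\mathfrak h$. Take a linear functional $\lambda$ which vanishes on $\mathfrak h_0$ but not on $\mathfrak h$. The map $\zeta\mapsto g(\zeta)U$ factors through $\mathfrak h/\mathfrak h_0$, where it is an immersion. For large $n$ we have $u-u'\in\mathfrak h$, and therefore, for some $c'>0$,
\begin{equation}\label{immersion}
\|P_U-P_{U'}\|\ge c'|\lambda(u-u')|-O(2^{-N}).
\end{equation}

Fix $0<\kappa<1$ and let $\mathcal E$ be the event that $|\lambda(u-u')|\le2^{-(q+\kappa)n}$. Let $\mathbb P_0$ be the law under which $u,u'$ have their actual marginals, share $\hat u$, and are conditionally independent given $\hat u$. The coset meets $O(2^{qn\ell})$ of the cells defined by $\hat u$. In each cell, the set where $\lambda$ is within $2^{-(q+\kappa)n}$ of a given value has Haar measure $O(2^{-qn\ell-\kappa n})$. Summing over the cells gives $\mathbb P_0(\mathcal E)=O(2^{-\kappa n})$.

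The relative entropy of the actual law of $(u,u')$ with respect to $\mathbb P_0$ is $I(u;u'|\hat u)\le I(u;A,B|\hat u)=o(n)$. Consequently
\[
\mathbb P(\mathcal E)\log(1/\mathbb P_0(\mathcal E))\le1+o(n),
\]
and $\mathbb P(\mathcal E)\to0$. Since $\kappa$ is arbitrarily small, \eqref{immersion} gives hypothesis (ii).

\emph{Step 4: the entropy does not increase.} Let $\tilde x$ be the point obtained from $x$ by keeping only the digits in $A$, and let $\tilde x'$ be its component in $E_1$. Let $\xi'$ consist of
\begin{itemize}
\item the digits in $A$ of the coordinates $i$ with $t_i>1$ and $e_i\notin W$;
\item the box $\langle\cdot\rangle_N$ containing the component of $P_Wg(\hat u)\tilde x$ in the levels below $1$.
\end{itemize}
This is a function of $(A,\hat u)$. Above level $1$ the space $W$ is a coordinate subspace. Below level $1$ the sides of the boxes are at least $2^{-qn}$, by the choice of $q$. So, given $u$, the variables $\xi'$ and $\langle Y\rangle_N$ determine each other up to $O(1)$ choices.

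The map $P_Ug(\Xi-u)$ on $E_1$ has kernel $U'$, and it sends $X'$ to within $O(2^{-N})$ of $P_Ug(\Xi)\tilde x'$. Moreover $(A,B,\Xi)$ has the same law as $(A,B,\tilde u)$. Using these facts, Lemma \ref{zero}(b) and \eqref{conserve}, we find
\begin{align*}
H_N(P_{U'}X'|\cF'_0,\Xi)&\le H_N(P_Ug(\Xi)\tilde x'\,|\,\xi',B,\Xi)+O(1)\\
&=H_N(P_Ug(\tilde u)\tilde x'\,|\,\xi',B,\tilde u)+O(1)\\
&\le H_N(P_UX'\,|\,\cF_0,\langle Y\rangle_N)+o(n)=Ne(U)+o(n).
\end{align*}
This contradicts Proposition \ref{perturb}.
\end{proof}

\section{Proof of Proposition \ref{keyprop}}\label{sec:key}

We bound the mass of a thin neighbourhood of a fibre of $\pi$ by counting the typical boxes which meet it. Keep the notation of Section \ref{sec:local}, now with $t\in(0,1]^d$, and put $z_i=\min(v_i/\chi_i,w_i)$.

Let $R_s(\omega)$ be the list of the $\omega_{i,n}$ with $n\le s\theta_i$, and let $Q_s(\omega)\subset\cA^\N$ be the cylinder it defines. The weighted Shannon--McMillan--Breiman theorem (\cite[Appendix A]{FH}, after \cite{KP}) states that
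\begin{equation}\label{SMB}
-\tfrac1s\log\rho(Q_s(\omega))\longrightarrow\hat h(\theta)\qquad\text{for $\rho$-almost every }\omega .
\end{equation}
By Egorov's theorem there is a set $G\subset\cA^\N$, of measure as close to $1$ as we like, on which this convergence is uniform, as is the convergence of the Birkhoff averages of each cylinder.

Put $s_*=1/\min_it_i$. For each $n$ take an arbitrary ball $\mathbf B_n\subset\R^k$ of radius $2^{-n}$ which meets $\pi x(G)$. Let $G_n$ contain one point of $\{\omega\in G:\pi x(\omega)\in\mathbf B_n\}$ from each cylinder $Q_{s_*n}$ which meets this set. We will show that
\begin{equation}\label{count}
\limsup_{n\to\infty}\tfrac1n\log|G_n|\le s_*\hat h(\theta)-\sum_iz_i .
\end{equation}
By \eqref{SMB}, the image of $\rho|_G$ under $\pi\circ x$ then gives mass at most $2^{-n\sum z_i+o(n)}$ to every ball of radius $2^{-n}$. At almost every point, this image has the same local dimensions as $\pi\mu$, by the differentiation theorem for measures. So the proposition follows from \eqref{count}.

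Let $\nu_n$ be the uniform measure on $G_n$, so that $\log|G_n|=H_{\nu_n}(R_{s_*n})$. We claim that for $0\le a<b\le s_*$,
\begin{equation}\label{window}
\Gamma:=\limsup_{n\to\infty}\frac{H_{\nu_n}(R_{bn})-H_{\nu_n}(R_{an})}{(b-a)n}\le\hat h(\theta)-\sum_{i:\,bt_i\le1}t_iz_i .
\end{equation}
Cut $[0,s_*]$ at the points $1/t_i$ and apply \eqref{window} to each piece. The $i$-th coordinate contributes to the sum on pieces of total length $1/t_i$, so this gives \eqref{count}.

To prove \eqref{window}, embed $\cA^\N$ in $\Omega$ as follows. Set $u=0$, copy the entries $\omega_{j,n}$, $j\in C\cup C^+$, into the $n$-th symbol of $\Omega_C$ for $n\ge1$, and use a fixed symbol for $n\le0$. Pass to a subsequence along which the upper limit $\Gamma$ is attained and
\[
\mathbf P_n=\frac1{(b-a)n}\int_{an}^{bn}\phi_s\nu_n\,ds
\]
converges weakly to a measure $\mathbf P$. Then $\mathbf P$ is invariant. By the choice of $G$, its marginal on $\Omega_C$ is the suspension of the process $(\omega_{j,n})_{j\in C\cup C^+}$ under $\rho$. This marginal is ergodic, so almost every ergodic component of $\mathbf P$ has it too.

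Let $L_\tau=\{i:t_i<\tau\}$, and define a graded subspace $K$ by
\[
K_\tau=\{\zeta\in E_\tau:\pi\zeta\in\pi\R^{L_\tau}\}\ \text{ if }b\tau\le1,\qquad K_\tau=E_\tau\ \text{ otherwise.}
\]
Fix an integer $l$. Let $\tilde u$ be $u$ rounded down to multiples of $2^{-l}$, and let $\tilde x$ be the point given by the digits in $A_l$. Put $\xi_l=\langle P_Kg(\tilde u)\tilde x\rangle_l$, which is within $O(1)$ boxes of $\langle P_KX\rangle_l$. We estimate $H_{\mathbf P}(A_l|\xi_l,B_l,\tilde u)$ from both sides.

\emph{Lower bound.} Let $an\le s\le bn-l$, with $s$ large in terms of $l$. Take two points of $G_n$ with the same value of $R_s$, and let $\zeta=\sum_\tau\zeta_\tau$ be the difference of their values of $X\circ\phi_s$. Then $\zeta$ is bounded, and by \eqref{scaling},
\[
\Big|\sum_\tau2^{-s\tau}\pi\zeta_\tau\Big|\le2^{1-n}.
\]
Let $\gamma>0$ be a lower bound for the gaps between levels. If $b\tau\le1$, reducing modulo $\pi\R^{L_\tau}$ gives
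\[
|P_K\zeta_\tau|=O(2^{s\tau-n}+2^{-\gamma s})=O(2^{-l\tau}).
\]
For the other levels $P_K\zeta_\tau=0$. So $R_s$ leaves $O(1)$ possibilities for $\xi_l\circ\phi_s$, with a constant independent of $l$.

The list $R_s$ also determines $B_l\circ\phi_s$, because $(s+l)\theta_C+1\le s\theta_j$ for $j\in C^+$ and large $s$. The phase $\tilde u\circ\phi_s$ is deterministic. Finally, $R_s$ and $A_l\circ\phi_s$ together determine $R_{s+l}$. Therefore
\[
H_{\phi_s\nu_n}(A_l|\xi_l,B_l,\tilde u)\ge H_{\nu_n}(R_{s+l})-H_{\nu_n}(R_s)-O(1).
\]
We integrate this over $s$ and use the concavity of conditional entropy. The four variables are locally constant off the set where some $u_C$ lies in $2^{-l}\Z$, and this set is $\mathbf P$-null. So we may let $n\to\infty$, obtaining
\begin{equation}\label{lower}
H_{\mathbf P}(A_l|\xi_l,B_l,\tilde u)\ge l\,\Gamma-O(1).
\end{equation}

\emph{Upper bound.} By Lemma \ref{zero}(b), the left side of \eqref{lower} is at most $H_{\mathbf P}(A_l|\xi_l,\cF_0\vee\cI)+o(l)$. Up to $O(1)$, the last entropy is the average of $F_l(K)$ over the ergodic components of $\mathbf P$. Fix a typical component, and let $I$ be given by Proposition \ref{local}.

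Since we know the marginals on the spaces $\Omega_C$, subadditivity gives
\[
\limsup_{l\to\infty}\tfrac1lF_l(\R^I)\le\sum_C\theta_C\Big(h(C\cup C^+)-h\big((C\setminus I)\cup C^+\big)\Big)\le\sum_{i\in I}\theta_iv_i .
\]
Here we used that $v\in\cP(h)$ and that $v(C\cup C^+)=h(C\cup C^+)$, by \eqref{tight}. Similarly, \eqref{tight} gives $w(L_\tau)=r(L_\tau)$. So if $b\tau\le1$ and $I_\tau=\{i\in I:t_i=\tau\}$, then
\[
\dim P_K\R^{I_\tau}=r(I_\tau\cup L_\tau)-r(L_\tau)\ge w(I_\tau).
\]
Proposition \ref{local} now yields
\[
\limsup_{l\to\infty}\tfrac1lF_l(K)\le\sum_{i\in I}\theta_iv_i-\sum_{i\in I:\,bt_i\le1}t_iw_i\le\sum_{i=1}^d\theta_iv_i-\sum_{i:\,bt_i\le1}t_iz_i ,
\]
because $t_iz_i$ is at most both $\theta_iv_i$ and $t_iw_i$. The right side does not depend on the component, and $\theta\cdot v=\hat h(\theta)$. As $F_l(K)/l$ is uniformly bounded, Fatou's lemma and \eqref{lower} give \eqref{window}. \qed

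\section{Proof of Theorems \ref{main} and \ref{sets}}\label{sec:main}

It remains to match Proposition \ref{keyprop} with the upper bounds $\Delta(t)$. We begin with a covering estimate.

\begin{lemma}\label{cover}
Let $t\in(0,1]^d$. For each $\omega$, the set $\pi x(Q_n(\omega))$ can be covered by $O(2^{n\hat r(\one-t)})$ balls of radius $2^{-n}$.
\end{lemma}

\begin{proof}
The set $x(Q_n(\omega))$ lies in a box with sides $O(2^{-nt_i})$. Order the coordinates so that $t_i$ is non-decreasing, and let $J$ be the set of $i$ for which $\pi e_i$ is not in the span of its predecessors. The image of the box lies in a parallelepiped with edges $O(2^{-nt_i})\pi e_i$, $i\in J$. Since $\sum_{i\in J}(1-t_i)=\hat r(\one-t)$, the lemma follows.
\end{proof}

\subsection*{Proof of Theorem \ref{main}}
Consider the function
\[
\sum_i\big(t_iv_i/\chi_i+(1-t_i)w_i\big),\qquad t\in[0,1]^d,\quad(v,w)\in\cP(h)\times\cP(r).
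\]
Its maximum over $(v,w)$ is $\Delta(t)$, and its minimum over $t$ is $\sum_i\min(v_i/\chi_i,w_i)$. The sets $\cP(h)$ and $\cP(r)$ are closed under decreasing coordinates, so the maximum of the latter sum is $D(\pi,\rho)$. The minimax theorem now gives \eqref{dual}.

For $\eps>0$, restrict $t$ to $[\eps,1]^d$ and take a saddle point $(t,v,w)$. Then $t,v,w$ satisfy the hypotheses of Proposition \ref{keyprop}. Since $v_i\le h(\{i\})\le\chi_i$,
\[
D(\pi,\rho)\le\Delta(t)=\sum_i\min_{\eps\le\sigma\le1}\big(\sigma v_i/\chi_i+(1-\sigma)w_i\big)\le\sum_i\min(v_i/\chi_i,w_i)+d\eps .
\]
Letting $\eps\to0$, we see that the lower local dimension of $\pi\mu$ is at least $D(\pi,\rho)$ almost everywhere.

Conversely, let $t\in(0,1]^d$. A set $G$ on which \eqref{SMB} holds uniformly meets at most $2^{n\hat h(t/\chi)+o(n)}$ cylinders $Q_n$. By Lemma \ref{cover}, $\pi x(G)$ has upper box dimension at most $\Delta(t)$. Countably many such sets carry $\pi\mu$, so its upper local dimension is at most $\Delta(t)$ almost everywhere. Since $\Delta$ is continuous, \eqref{dual} completes the proof. \qed

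\subsection*{Proof of Theorem \ref{sets}}
The lower bound follows from Theorem \ref{main}. For the upper bound we adapt the argument of McMullen \cite{McMullen} and Kenyon and Peres \cite{KP}. Let $p_I$ denote the marginal of $p$ on the coordinates in $I$, and write $\Delta_p$ for the function $\Delta$ associated with $p^\N$.

Fix $t\in(0,1]^d$. Let $\sigma_1>\dots>\sigma_q$ be the distinct values of the $\theta_i=t_i/\chi_i$, and put $\sigma_{q+1}=0$ and $I_j=\{i:\theta_i\ge\sigma_j\}$. Choose $p$ to maximize
\[
\sum_j(\sigma_j-\sigma_{j+1})H(p_{I_j}),
\]
which is $\hat h(\theta)$ for $p^\N$, and let $M$ be the maximum. As $I_q=[d]$, the vector $p$ is strictly positive. For $a\in\cD$ put $\varphi_j(a)=-\log p_{I_j}(a|_{I_j})$. The Lagrange condition reads
\[
\sum_j(\sigma_j-\sigma_{j+1})\varphi_j(a)=M\qquad\text{for all }a\in\cD .
\]
For $\omega\in\cD^\N$ let $\Sigma_j(s)=\sum_{n\le s}\varphi_j(\omega_n)$. Then
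\[
-\log p^\N(Q_s(\omega))=\sum_j\big(\Sigma_j(s\sigma_j)-\Sigma_j(s\sigma_{j+1})\big).
\]
Since $\Sigma_j(s)=O(s)$, a change of variables gives $\int_1^S\Sigma_j(s\sigma)s^{-2}ds=\sigma\int_1^S\Sigma_j(s)s^{-2}ds+O(1)$ for each fixed $\sigma\ge0$. Hence
\[
\int_1^S-\log p^\N(Q_s(\omega))\,\frac{ds}{s^2}=M\int_1^S\frac{ds}s+O(1).
\]
It follows that $\liminf_n-\frac1n\log p^\N(Q_n(\omega))\le M$ for \emph{every} $\omega\in\cD^\N$.

Given $\eps>0$ and $n_0$, stop each $\omega$ at the first $n\ge n_0$ with $p^\N(Q_n(\omega))\ge2^{-n(M+\eps)}$. This covers $\cD^\N$ by disjoint cylinders $Q_n$, over which $\sum2^{-n(M+\eps)}\le1$. By Lemma \ref{cover},
\[
\dim_H\pi\Lambda\le M+\hat r(\one-t)=\max_p\Delta_p(t).
\]
The function $\Delta_p(t)$ is jointly continuous, concave in $p$ and convex in $t$. By the minimax theorem and \eqref{dual},
\[
\dim_H\pi\Lambda\le\min_{t\in[0,1]^d}\max_p\Delta_p(t)=\max_pD(\pi,p^\N).
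\]
This proves the theorem. \qed

\subsection*{Proof of Corollary \ref{nonprincipal}}
For non-principal $\pi$ we have $r(I)=\min(k,|I|)$. The entropy constraints in \eqref{LP} already imply $z_i\le1$, so the rank constraints reduce to $\sum_iz_i\le k$. Hence $D(\pi,\rho)=\min(k,D(\mathrm{id},\rho))$, and Theorem \ref{main} gives the statement for measures. By \cite[Theorem 1.1]{KP}, every non-empty closed $T$-invariant set $\Lambda$ supports an ergodic measure of dimension $\dim_H\Lambda$. This gives the lower bound for $\dim_H\pi\Lambda$, and the upper bound is trivial. \qed

\end{document}
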